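\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Global uniqueness in an inverse boundary value problem for harmonic differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of the Laplacian on $k$-forms, measured on any open piece of the boundary, determines a smooth compact connected Riemannian manifold of dimension $n\ge3$ up to isometry, for every $k$. Joshi and Lionheart recovered the Taylor series of the metric at the boundary, and Krupchyk, Lassas and Uhlmann recovered real analytic manifolds. For $0<k<n$ the result holds also in dimension two, and an unknown potential is determined together with the metric. The proof rests on a local uniqueness theorem for systems of any rank with scalar principal part. Its central estimate is an energy identity for an ultrahyperbolic operator in an auxiliary metric of negative curvature.
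\end{abstract}

\section{Introduction}

The recovery of a metric from boundary measurements is less well understood for elliptic systems than for a single equation, and the Laplacian on differential forms is the basic geometric example. Joshi and Lionheart~\cite{jl}, extending the scalar theorem of Lee and Uhlmann~\cite{lu}, showed that its Dirichlet-to-Neumann map determines the Taylor series of the metric at the boundary. Here we determine the whole manifold, in every degree, from measurements on an arbitrarily small part of the boundary and without assuming analyticity.

Throughout, $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $n\ge2$ with non-empty boundary. It need not be orientable. The Laplacian $\Delta_g=d\delta+\delta d$ on real $k$-forms differs from $\nabla^*\nabla$ by a curvature endomorphism. A \emph{potential} is a smooth endomorphism $q$ of the bundle of $k$-forms. We always assume that $(\Delta_g+q)u=0$ is uniquely solvable when all components of $u$ are prescribed on $\p M$. For $q=0$ this is automatic~\cite{ds,klu}.

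In boundary normal coordinates $(x',x_n)$ write $u=\alpha+dx_n\wedge\beta$, with $\alpha$ and $\beta$ free of $dx_n$. For an open set $\Gamma\subset\p M$ define
$$\Lambda^\Gamma_{g,q}:(\alpha,\beta)|_{\p M}\mapsto(\p_n\alpha,\p_n\beta)|_\Gamma ,\qquad(\Delta_g+q)u=0,$$
on smooth data compactly supported in $\Gamma$. For $q=0$ and $\Gamma=\p M$ this is the map of~\cite{jl}. The natural Neumann data are treated in Section~\ref{sec:bc}.

\begin{thm}\label{main}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be as above, of dimension $n$, and let $\Gamma$ be a non-empty open subset of both boundaries.

\noindent(i) Let $n\ge3$ and $0\le k\le n$. If $\Lambda^\Gamma_{g_1,0}=\Lambda^\Gamma_{g_2,0}$, there is a smooth isometry $\Phi:M_1\to M_2$ which is the identity on $\Gamma$.

\noindent(ii) Let $n\ge2$ and $0<k<n$. If $\Lambda^\Gamma_{g_1,q_1}=\Lambda^\Gamma_{g_2,q_2}$, there is such an isometry, and $\Phi^*q_2=q_1$.
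\end{thm}

Part (ii) includes the Helmholtz equation on forms at any fixed frequency outside the Dirichlet spectrum.

Krupchyk, Lassas and Uhlmann~\cite{klu} proved uniqueness for real analytic manifolds with $q=0$, following the scalar work~\cite{lau}. Jin and Wang~\cite{jw} treat a smaller set of data, for metrics which are analytic or have harmonic curvature; we do not consider that smaller set. The smooth case $k=0$, and with it $k=n$, was settled in a recent preprint of OpenAI~\cite{oa1}. A second preprint~\cite{oa2} treats the connection Laplacian on a trivial Hermitian bundle of rank two, for $n\ge3$ and without a potential. Neither statement covers $0<k<n$, where the bundle has rank $\binom nk$ and the operator has a curvature term.

The plan of our proof is that of~\cite{oa1,oa2}. One attaches a cap to the boundary and matches the solutions generated by sources in it, as in~\cite{lau,lls}. One then continues a mixed Green kernel in two variables, uses it to transfer solutions across small spheres, and shows that the coefficients approach each other as the spheres shrink. Fixing the gauge by matrix solutions and their traces also comes from~\cite{oa2}.

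Three steps are different. The angular estimate of those papers is replaced by an energy identity, related to Pestov's identity in negative curvature~\cite{pes,ps}. The first moment of the transfer is made exactly trace free, which replaces the finite type argument of~\cite{oa2} and works in every rank and in dimension two. Finally, the remaining conformal factor is removed by using the curvature of the bundle of forms. No result of~\cite{oa1,oa2} is assumed.

\section{Boundary conditions}\label{sec:bc}

Suppose that $\Gamma$ is oriented, so that the Hodge star is defined near $\Gamma$, and let $\iota$ be the inclusion of the boundary. The natural Dirichlet-to-Neumann map~\cite{ds,jl} is
$$\Pi^\Gamma_{g,q}:(\iota^*u,\iota^*{*u})\mapsto(\iota^*{*du},\iota^*\delta u)|_\Gamma,$$
again for solutions whose boundary values are compactly supported in $\Gamma$.

\begin{cor}\label{natural}
Theorem~\ref{main} holds with $\Pi^\Gamma$ in place of $\Lambda^\Gamma$.
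\end{cor}

The proof is at the end of Section~\ref{sec:global}. The restrictions on $n$ and $k$ cannot be relaxed. Let $k=0$, or dually $k=n$, and change $g$ by a conformal factor equal to one near $\p M$. If $n=2$ and $q=0$, the data do not change. In any dimension, the covariance of the conformal Laplacian shows that the change can be compensated by a change of $q$, so (ii) fails for these two degrees. See~\cite{dehkn} for scalar counterexamples with a prescribed potential.

\section{Factorization and symbol calculation}

From now on we assume the hypotheses of Theorem~\ref{main}, with $q_j=0$ in case (i). Let $\varrho$ denote the action of 2-vectors, viewed as skew endomorphisms, on $k$-forms. It is injective for $0<k<n$, since a skew matrix vanishes if all sums of $k$ of its $n$ eigenvalues vanish.

\begin{prop}\label{jets}
In boundary normal coordinates $g_1$ and $g_2$ have the same Taylor series on $\Gamma$, and so do $q_1$ and $q_2$.
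\end{prop}

For $n\ge3$ and $q=0$ this is the theorem of~\cite{jl}. We follow its method, but use the odd part of the symbol, as is done for connections in~\cite{cekic,oa2}.

\begin{proof}
Write $g_j=dx_n^2+h_j$ and $\Delta_{g_j}+q_j=-\p_n^2+E_j\p_n+P_j$, with $E_j$ an endomorphism and $P_j$ tangential. The factorization of~\cite[Proposition 3.1]{jl} is unaffected by the potential and the dimension. It gives classical pseudo-differential operators $\mathcal B_j(x_n)$ with principal symbol $-|\xi|_{h_j}I$ such that, modulo smoothing operators, $\mathcal B_j(0)$ is the Dirichlet-to-Neumann map and $\p_n\mathcal B_j+\mathcal B_j^2-E_j\mathcal B_j=P_j$. Hence $h_1=h_2$ on $\Gamma$.

Suppose that $h_2-h_1=x_n^l\theta+O(x_n^{l+1})$ with $l\ge1$, and that $q_2-q_1=O(x_n^{l-2})$. The difference $\mathcal C=\mathcal B_2-\mathcal B_1$ satisfies
$$\p_n\mathcal C+\mathcal B_1\mathcal C+\mathcal C\mathcal B_2-E_2\mathcal C=P_2-P_1+(E_2-E_1)\mathcal B_1 .$$
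Expand the symbols in $x_n$, and give degree $m-a$ to $x_n^a$ times a symbol homogeneous of order $m$. The right side has degree at most $2-l$; call its part of that degree $f$. On the top degree part of the symbol of $\mathcal C$ the left side acts by $\p_n-2|\xi|$, which is invertible on polynomials in $x_n$. So $\mathcal C$ has degree at most $1-l$, and the symbol of order $1-l$ of $\mathcal C(0)$ is
\begin{equation}\label{symbol}
-\int_0^\infty e^{-2|\xi|x_n}f\,dx_n .
\end{equation}
By hypothesis this vanishes.

Let $0<k<n$. The only part of $f$ which is odd in $\xi$ comes from the tangential first order terms, through the Christoffel symbols with one normal index. It is $\pm il\,x_n^{l-1}\varrho(\p_n\wedge\theta\xi)$, so $\theta=0$. For $l\ge2$, what then remains of $f$ is the term of order $x_n^{l-2}$ in $q_2-q_1$, which must vanish too.

For $k=0$ we have $f=-x_n^l\theta(\xi,\xi)+\frac l2x_n^{l-1}|\xi|\tr\theta$, so \eqref{symbol} equals $l!\,(2|\xi|)^{-l-1}(\theta(\xi,\xi)-|\xi|^2\tr\theta)$. As $n\ge3$, this gives $\theta=0$. For $k=n$, write $u$ as a multiple of the volume form. The map becomes the scalar map plus $\frac12\tr(h^{-1}\p_nh)$. For $l=1$ this reverses the sign of $\tr\theta$ in the last formula, which again gives $\theta=0$; after that the scalar maps agree. Induction on $l$ finishes the proof.
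\end{proof}

Take $0\le\psi\in C_c^\infty(\Gamma)$, not identically zero, and attach to $M_j$ the cap $U=\{-\psi(x')<x_n<0\}$ to obtain a manifold $\tilde M_j$. By Proposition~\ref{jets} the metrics and potentials extend smoothly so as to agree on $U$. After replacing $\psi$ by a small multiple, the Dirichlet problems on $\tilde M_j$ are still uniquely solvable. Let $G_j$ denote their solution operators, and also the kernels of these.

\begin{lemma}\label{cap}
$G_1=G_2$ on $U\times U$.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(U)$, the restriction of $G_1f$ to $\p M_1$ is supported in $\supp\psi$. The solution on $M_2$ with the same Dirichlet data has the same Neumann data on $\Gamma$. It therefore joins with $G_1f|_U$ to give a weak solution in $H^1_0(\tilde M_2)$ with source $f$, which must be $G_2f$.
\end{proof}

\section{A local theorem for systems}\label{sec:local}

We now consider operators
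$$L=-g^{ab}\p_a\p_b+B^a\p_a+V$$
on $\R^N$-valued functions, where $g$ is a smooth metric and $B^a,V$ are arbitrary smooth real matrices. Repeated indices are summed. A \emph{Green kernel} is a matrix distribution $G(y,x)$ with $L_yG=L'_xG=\delta(y-x)I$, where the transpose $L'$ acts on rows.

\begin{thm}\label{local}
Let $L_1,L_2$ have Green kernels $G_1,G_2$ on a connected open set $O\subset\R^n$, $n\ge2$. Let $W\subset O$ be an open set which near $p\in O$ is one side of a smooth hypersurface through $p$. Suppose that $L_1=L_2$ on $W$ and $G_1=G_2$ on $W\times W$. Then near $p$
$$L_1=c\,J^{-1}(\Psi^*L_2)J,$$
where $\Psi$ is a diffeomorphism, $J$ is an invertible matrix function and $c>0$, with $\Psi=\mathrm{id}$, $J=I$ and $c=1$ on $W$.
\end{thm}

The proof occupies this section and the next. We use three standard facts.

First, a vector function with $|g^{ab}\p_a\p_bv|\le C(|v|+|\p v|)$ on a connected open set vanishes identically if it vanishes on a non-empty open subset~\cite{aron}.

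Second, call $\varphi$ a \emph{weight} for $L$ on a bounded open set $O'$ if, on the closure, $d\varphi\ne0$ and $\Hess_g\varphi$ has positive trace on every 2-plane containing $\nabla\varphi$. Then~\cite[Theorem 8.3.1]{hor}
\begin{equation}\label{carl}
\|e^{\tau\varphi}v\|_{L^2}\le C\|e^{\tau\varphi}Lv\|_{L^2},\qquad v\in H^2_0(O'),\quad\tau\ge\tau_0 .
\end{equation}
The matrix terms are absorbed in the scalar estimate, and the constants are uniform under small smooth changes of $L$.

Third, a Green kernel differs from a parametrix of order $-2$ by a smooth kernel. So with $D=\p_x+\p_y$ we have, locally,
\begin{equation}\label{green}
|\p_y^\alpha\p_x^\beta D^\gamma G|\le C|x-y|^{2-n-|\alpha|-|\beta|},\qquad|\alpha|\ge1 .
\end{equation}

The next lemma is a familiar form of Runge approximation (compare~\cite{lls,oa2}). It applies equally to bundles over connected manifolds.

\begin{lemma}\label{points}
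Let $f$ range over $C_c^\infty(U_0)$, where $U_0$ is open and non-empty. The values of $Gf$ at two distinct points can be prescribed arbitrarily. At $p\notin\overline{U_0}$, every 2-jet with $Lu(p)=0$ is the jet of some $Gf$.
\end{lemma}

\begin{proof}
Let $\mu$ be a distribution supported at the points in question which annihilates every $Gf$. Then $v=G'\mu$ solves $L'v=\mu$ and vanishes on $U_0$. By unique continuation $v$ is supported at those points. But $L'$ raises the order of such a distribution by exactly two. So $\mu=0$ if it has order zero, and $\mu(u)$ is a linear function of $Lu(p)$ if it has order at most two.
\end{proof}

To begin the proof of Theorem~\ref{local}, choose coordinates with $p=0$, $W=\{x_n<0\}$ near $0$, and $g_1(0)=I$. Call $(u_1,u_2)$ a \emph{pair} if $L_ju_j=0$ near $0$ and $u_1=u_2$ on $W$. Sources compactly supported in $W$ give pairs $(G_1f,G_2f)$, so every 2-jet at $0$ allowed by $L_1$ belongs to a pair.

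We make three normalizations. Each preserves the hypotheses, with kernels and pairs transformed accordingly. First conjugate the $L_j$ by a matrix pair equal to $I$ at $0$. Then $V_j=0$, and constants are pairs.

Next take matrix pairs $X^a_j$, $1\le a\le n$, with $X^a_j(0)=0$ and $\p_bX^a_j(0)=\delta^a_bI$. For $y,y'$ near $0$, the equations $X^a_2(y')-X^a_1(y)=K^b\,\p_bX^a_1(y)$ determine matrices $K^b(y,y')$, and $\p K^b/\p y'_a=\delta^b_aI$ at the origin. By the implicit function theorem, the conditions $\tr K^b=0$ define a map $y'=\Psi(y)$. It is the identity on $W$, and hence a diffeomorphism near $0$. Pull $L_2$ back by $\Psi$.

Finally multiply $L_2$ by $g_1^{nn}/g_2^{nn}$. We now have
\begin{equation}\label{gauge}
\begin{gathered}
X^a_2-X^a_1=K^b\p_bX^a_1,\qquad\tr K^b=0,\\
\tilde L:=L_2-L_1=-\tilde g^{ab}\p_a\p_b+\tilde B^a\p_a,\qquad\tilde g^{nn}=0,
\end{gathered}
\end{equation}
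and it remains to prove that $\tilde L=0$ near $0$.

Dilate the coordinates by $\eps^{-1}$, so that the kernels become $\eps^{n-2}G_j(\eps y,\eps x)$, and keep the same notation. On each fixed ball, as $\eps\to0$:
\begin{itemize}
\item $L_j\to-\sum\p_a^2$ smoothly, and $\tilde L=O(\eps^\infty)$ because it vanishes on $W$;
\item \eqref{green} holds uniformly, and away from the diagonal the $G_j$ and their derivatives are $O(\eps^{-1})$;
\item there is a finite family $\mathcal U$ of pairs converging smoothly to a basis of the $\R^N$-valued homogeneous harmonic polynomials of degrees one and two. It includes the columns of the rescaled matrices $\eps^{-1}X_j^a(\eps\,\cdot)$, for which \eqref{gauge} still holds with $K^b$ rescaled.
\end{itemize}

A \emph{joint solution} is a matrix function $F(y,x)$ with $L_{2,y}F=0$ and $L'_{1,x}F=0$. The sum of these operators is elliptic, so joint solutions are smooth and have unique continuation, jointly as well as in each variable. We extend them by a weighted version of Ehrenpreis' proof of Hartogs' theorem~\cite{ehr}.

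\begin{lemma}\label{hartogs}
Let $\varphi_1,\varphi_2$ be weights for $L_1'$ on $O_1$ and for $L_2$ on $O_2$, and put $\varphi(y,x)=\varphi_1(x)+\varphi_2(y)$ on $O_2\times O_1$. Let $F$ be a joint solution outside a relatively closed set $\Sigma$, and suppose that $\chi\in C_c^\infty(O_2\times O_1)$ equals one near $\Sigma\cap\{\varphi\ge0\}$. For every $\gamma>0$ there is a joint solution $\tilde F$ on $\{\varphi>\gamma\}$ which equals $F$ whenever $y$ is outside the projection of $\supp\chi$. Moreover
$$\|\tilde F\|_{L^2}\le C\|(1-\chi)F\|_{H^4(\varphi>0)},$$
uniformly under small smooth changes of the operators.
\end{lemma}

\begin{proof}
Write $P=L'_{1,x}$, $Q=L_{2,y}$ and $u=(1-\chi)F$. Multiply $Pu$ and $Qu$ by a function of $\varphi$ which is zero for $\varphi\le\gamma/4$ and one for $\varphi\ge\gamma/2$. This gives $f_1,f_2\in C_c^\infty(O_2\times O_1)$ such that $e=Qf_1-Pf_2$ is supported in $\{\varphi\le\gamma/2\}$.

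Let $\pi_\tau$ be the orthogonal projection of $L^2(O_1,e^{2\tau\varphi_1}dx)$ onto $PH^2_0(O_1)$, which is closed by \eqref{carl}. It acts on $x$ and on rows, so it commutes with $Q$. Define $v_\tau(y,\cdot)\in H_0^2(O_1)$ by $Pv_\tau=\pi_\tau f_1$. Then
$$Q(f_1-Pv_\tau)=(1-\pi_\tau)e,\qquad P(Qv_\tau-f_2)=\pi_\tau e .$$
Put $\|\cdot\|_\tau=\|e^{\tau\varphi}\cdot\|_{L^2}$. Applying \eqref{carl} in $y$ to the first equation and in $x$ to the second gives
$$\|f_1-Pv_\tau\|_\tau+\|Qv_\tau-f_2\|_\tau\le Ce^{\gamma\tau/2}\|e\|_{L^2}.$$
A further application in $x$ gives the same bound for $\|v_{\tau+1}-v_\tau\|_\tau$. As $\tau$ increases in unit steps, $v_\tau$ therefore converges in $L^2(\varphi>\gamma)$ to a solution $v$ of $Pv=f_1$, $Qv=f_2$. It vanishes for each $y$ with $f_1(y,\cdot)=0$. Take $\tilde F=u-v$.
\end{proof}

\begin{prop}\label{start}
Let $\delta>0$. For small $\eps$ there is a joint solution $F$ on $\{|y|<5,\ \delta<|x-y|<1\}$ which equals $G_1$ for $y\in W$. Moreover $F-G_1\to0$ in $C^1$ as $\eps\to0$.
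\end{prop}

\begin{proof}
By a fixed dilation, it suffices to work on $\{|y|<\rho,\ \delta<|x-y|<\rho\}$ for one $\rho>0$ and all $\delta$. For distinct points $a,b$ of the hyperplane $x_n=-1$ put
$$f(x)=\log|x-a|-\log|x-b|,\qquad\nabla f(0)=b/|b|^2-a/|a|^2 .$$
Inversion maps the hyperplane to a punctured sphere, so $\nabla f(0)$ can have any direction. Hence there are $\rho\in(0,1/4)$, $c>0$ and finitely many open cones covering $\R^n\setminus0$, each with a function $f$ such that $f(x)-f(y)\ge c|x-y|$ when $|x|,|y|\le2\rho$ and $x-y$ is in the cone.

Fix one cone. Put $\gamma=c\delta/8$, $O_1=O_2=\{x_n>-1/2,\ |x|<R\}$ and
$$\varphi_1^0=f-\alpha\log|\cdot-a|,\qquad\varphi_2^0=-f-\alpha\log|\cdot-b|,\qquad0<\alpha<1 .$$
Their critical points lie on the line through $a$ and $b$, away from $\overline{O_1}$. Let $a^*=(x-a)/|x-a|^2$, and similarly $b^*$. The trace of $\Hess\log|x-a|$ on a 2-plane is $2|a^{*\perp}|^2$, where $\perp$ denotes the component normal to the plane. If the plane contains $\nabla\varphi_1^0=(1-\alpha)a^*-b^*$, the trace of $\Hess\varphi_1^0$ is therefore $2\alpha(1-\alpha)|a^{*\perp}|^2\ge0$. The same applies to $\varphi_2^0$. Thus
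$$\varphi_j=\varphi_j^0+\eta(\varphi^0_j)^2-\gamma/2$$
are weights when $\eta>0$ and then $\eps$ are small.

The function $f$ is bounded on $\{x_n\ge-1/2\}$. So, choosing $\alpha$ small, then $R$ large, then $\eta$ small, we get $\varphi<-\gamma/2$ on the diagonal and where $|x|$ or $|y|$ is at least $R-1$. We also get $\varphi>6\gamma$ on the required region when $x-y$ is in the cone.

The function equal to $G_1$ for $y\in W$ and to $G_2$ for $x\in W$ is a joint solution outside $\Sigma=\{x=y\}\cup\{x_n\ge0,\ y_n\ge0\}$. Apply Lemma~\ref{hartogs} with $\chi$ supported in $\{y_n>-\rho/2\}$. The difference $H=\tilde F-G_1$ is $O(\eps^{-1})$ in $L^2$, vanishes for $y_n<-\rho/2$, and satisfies $L_2H=-\tilde LG_1=O(\eps^\infty)$. Cut it off by a function of $\varphi$ which rises from zero to one on $[2\gamma,3\gamma]$. Then \eqref{carl} and interior estimates in $y$ give, for every $l$,
$$\|H\|_{L^2(\varphi>4\gamma)}\le C_le^{C\tau}\eps^l+Ce^{-\gamma\tau}\eps^{-1}.$$
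Taking $\tau=2\gamma^{-1}\log(1/\eps)$ shows that $H=O(\eps)$. Interior estimates give the same for its derivatives on the required region.

The regions belonging to the different cones are products in the variables $(y,x-y)$. Each component of an overlap thus contains points with $y_n<-\rho/2$, so the extensions agree. Likewise they equal $G_1$ for all $y\in W$.
\end{proof}

\section{Continuation towards the diagonal}\label{sec:shrink}

Let $\phi(y)=|y+e_n|^{-1}$, so that $\phi(0)=1$ and $\{\phi>1\}\subset W$. Put $\lambda=1+\frac1{10n}$ and, for a large $t_0$,
\begin{gather*}
t_m=\lambda^mt_0,\qquad\sigma_0=\tfrac13,\qquad\sigma_{m+1}=\sigma_m+t_m^{-1/2}<\tfrac12,\\
Y_m=\{\sigma_m<\phi<2\},\qquad r_m=\exp\bigl(-t_m(\phi-\sigma_m)-t_m^{1/2}\bigr),\\
\Omega_m=\{(y,x):y\in Y_m,\ r_m(y)/2<|x-y|<t_m^{-2}\}.
\end{gather*}
Let $S$ be the strip $\{0<\phi-\sigma_{m+1}<2/t_{m+1}\}$. Directly from the definitions,
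\begin{equation}\label{radii}
r_m\le e^{-\sqrt{t_m}}\ \text{ on }Y_m,\qquad r_m\le r_{m+1}^{1/\lambda},\qquad r_m/r_{m+1}\le e^{-\sqrt{t_m}/2}\ \text{ on }S .
\end{equation}
For a function $H(y,x)$ define
$$[H]_m(y)=r_m(y)^{-1}\|H(y,\cdot)\|_{L^2(2r_m(y)<|x-y|<3r_m(y))} .$$
We prove the following statement by induction on $m$.

\medskip\noindent$(A_m)$\quad\emph{There is a joint solution $F$ on $\Omega_m$, equal to $G_1$ for $y\in W$, such that $H=F-G_1$ satisfies} $\int_{Y_m}\bigl([H]_m^2+[DH]_m^2\bigr)\,dy\le1$.

\medskip
All constants below are independent of $m$, of large $t_0$ and of small $\eps$. We first fix $t_0$ large enough for the inductive step. Proposition~\ref{start} then gives $(A_0)$ for a sufficiently small $\eps$.

\begin{lemma}\label{transfer}
Let $F$ be a joint solution on $\Omega_m$, equal to $G_1$ for $y\in W$, and write $r=r_m(y)$. For every pair in the span of $\mathcal U$,
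\begin{equation}\label{moment}
|u_2(y)-u_1(y)|\le Cr^{n/2}[H]_m\sup_{B(y,3r)}|\p u_1| .
\end{equation}
For $|x-y|\ge4r$,
\begin{equation}\label{decay}
\begin{aligned}
|H|+|x-y|\,|\p_xH|&\le Cr^{n/2}|x-y|^{1-n}[H]_m,\\
|DH|&\le Cr^{n/2}|x-y|^{1-n}\bigl([H]_m+[DH]_m\bigr).
\end{aligned}
\end{equation}
The bounds \eqref{decay} also hold with $H$ replaced by its product with a smooth function of $y$.
\end{lemma}

\begin{proof}
Take a cutoff $\chi_y(x)=\chi_0((x-y)/r)$ equal to one near $\overline{B(y,2r)}$ and supported in $B(y,3r)$. For a solution $u$ of $L_1u=0$ near $\overline{B(y,3r)}$, define
$$Tu(y)=\int F(y,x)\,L_1(\chi_yu)(x)\,dx .$$
Since $L_1'F=0$, this does not depend on the cutoff. We may therefore freeze the cutoff locally in $y$, and so $L_2Tu=0$. The same integral with $G_1$ in place of $F$ equals $u(y)$, so $Tu=u$ on $W$.

By unique continuation on $Y_m$ we get $Tu_1=u_2$ for pairs, and in particular $T$ fixes constants. Thus
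$$Tu(y)-u(y)=\int H(y,x)\,[L_1,\chi_y]\bigl(u-u(y)\bigr)(x)\,dx ,$$
and the Cauchy--Schwarz inequality gives \eqref{moment}.

Now $T\bigl(G_1(\cdot,x)\bigr)(y)$ and $F(y,x)$ are joint solutions on the connected set $\Omega_m\cap\{|x-y|>3r\}$, and they agree for $y\in W$. Hence they are equal, that is,
$$H(y,x)=\int H(y,\tilde x)\,[L_1,\chi_y]\bigl(G_1(\cdot,x)-G_1(y,x)\bigr)(\tilde x)\,d\tilde x .$$
With \eqref{green} this gives the first line of \eqref{decay}. For the second, differentiate in $y$ with $x-y$, $\tilde x-y$ and $r$ held fixed. The derivative falls on the coefficients of $L_1$, or acts as $D$ on $H$ or on $G_1$, and \eqref{green} applies again. The identity remains true when $H$ is multiplied by a function of $y$.
\end{proof}

\begin{lemma}\label{coeff}
If $(A_m)$ holds, then on $Y_{m+1}$
\begin{equation}\label{small}
|\tilde g|+|\p\tilde g|\le r_{m+1}^{n/2+3/4},\qquad|\tilde B|\le r_{m+1}^{n/2-1/4}.
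\end{equation}
\end{lemma}

\begin{proof}
Write $r=r_m$ and $K=K^b\p_b$. For a pair in $\mathcal U$ put $e=u_2-u_1-Ku_1$. Given $y$, choose constant vectors $\mu_a$ so that $u_1-X^a_1\mu_a$ has zero gradient at $y$. Its gradient on $B(y,3r)$ is then $O(r)$. By \eqref{gauge}, $e(y)$ is the difference at $y$ of the two members of the pair $u_j-X_j^a\mu_a$. So \eqref{moment} and $(A_m)$ give
$$\|r^{-n/2}K^b\|_{L^2(Y_m)}+\|r^{-n/2-1}e\|_{L^2(Y_m)}\le C .$$
The functions $K^b$ and $e$ are bounded in every $C^l$, and vanish on $W$. Use the inequality
$$|\p^\alpha f(y)|\le C\bigl(\rho^{-|\alpha|-n/2}\|f\|_{L^2(B(y,\rho))}+\rho^{l-|\alpha|}\|f\|_{C^l}\bigr),$$
with $\rho$ a small fixed power of $r(y)$ and $l$ large. Since $\rho\ll1/t_m$, the function $r$ is comparable to $r(y)$ on this ball. With $\eta=1/100$ we obtain, for $\phi\ge\sigma_m+\frac12t_m^{-1/2}$,
$$|\p^\alpha K^b|\le Cr^{n/2-\eta},\qquad|\p^\alpha e|\le Cr^{n/2+1-\eta},\qquad|\alpha|\le2 .$$

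If a second order operator $R$ has no $\p_n^2$ term and no term of order zero, its coefficients are bounded pointwise by $C\max_{\mathcal U}|Ru_1|$. This is because $\mathcal U$ is close to a basis of harmonic polynomials. Applying this to $\tilde Lu_1=-L_2(Ku_1+e)$ gives $|\tilde g|+|\tilde B|\le Cr^{n/2-\eta}$.

To improve the bound on $\tilde g$, take $R=\tilde L+[L_1,K]$. As $n\ge2$,
$$Ru_1=-\tilde LKu_1-L_2e=O(r^{n/2+1-2\eta}).$$
The commutator $[L_1,K]$ has order two, with principal part
$$\bigl(-2g_1^{al}\p_lK^b+K^l\p_lg_1^{ab}+[B_1^a,K^b]\bigr)\p_a\p_b .$$
These coefficients are trace free by \eqref{gauge}. So the principal coefficients of $R$ have traces $-N\tilde g^{ab}$. Subtract from $R$ the matrix multiple of $L_1$ which removes $\p_n^2$. That matrix is trace free because $\tilde g^{nn}=0$, so the traces are unchanged. Hence $|\tilde g|\le Cr^{n/2+1-2\eta}$, and another interpolation gives $|\p\tilde g|\le Cr^{n/2+1-3\eta}$ on $Y_{m+1}$. Now $r\le r_{m+1}^{1/\lambda}$ gives \eqref{small}, with room to absorb the constants.
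\end{proof}

Assume $(A_m)$, and write $t=t_{m+1}$, $r=r_{m+1}$ and $\hat g_j=r^{-2}g_j$. For $y\in Y_{m+1}$ and $|x-y|<t^{-2}$, let $s(y,x)$ be the $\hat g_1$-distance. On these balls $r/r(y)=1+O(1/t)$. So $s$ is smooth off the diagonal, and is within one per cent of $|x-y|/r(y)$. Put $\kappa=t\,r(y)^2$, and note that $\kappa s^2\le1$.

Until the end of this section, norms of tensors, gradients, Laplacians and volumes refer to $\hat g_1$ in each variable. We identify the tangent spaces at $x$ and $y$ by parallel transport, and use $\parallel$ and $\perp$ for components along and normal to the joining geodesic.

\begin{lemma}\label{hess}
We have $|\Delta_xs-\Delta_ys|\le Ct\kappa s$. On a tangent vector $(\xi,\eta)$ to the product,
$$\Hess s\ge c_0\Bigl(s^{-1}|\xi^\perp-\eta^\perp|^2+\kappa s\bigl(|\xi^\perp|^2+|\eta^\perp|^2\bigr)\Bigr).$$
\end{lemma}

\begin{proof}
The sectional curvature of $\hat g_1$ on a plane $\mathcal P$ is
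$$r^2\bigl(\sec_{g_1}(\mathcal P)-t\tr_{\mathcal P}\Hess\phi-t^2|\nabla\phi-\pi_{\mathcal P}\nabla\phi|^2\bigr),$$
where the bracket is computed in $g_1$ and $\pi_{\mathcal P}$ is the orthogonal projection. The Euclidean Hessian of $\phi$ has radial eigenvalue $2\phi^3$ and tangential eigenvalues $-\phi^3$. Its trace is thus positive on planes containing $\nabla\phi$. By compactness, for large $t$ and small $\eps$ the curvature lies between $-Ct\kappa$ and $-c\kappa$. Hessian comparison gives the first claim.

By the second variation formula, $\Hess s\ge\int_0^s(|J'|^2+c\kappa|J|^2)$, where $J$ is the normal Jacobi field with end values $\xi^\perp,\eta^\perp$. Now use $|\xi^\perp-\eta^\perp|^2\le s\int|J'|^2$ and
$$s|\xi^\perp|^2,\ s|\eta^\perp|^2\le2\int|J|^2+2s^2\int|J'|^2,$$
together with $\kappa s^2\le1$.
\end{proof}

\begin{lemma}\label{sweep}
$F$ extends as a joint solution to $\Omega_{m+1}$, and still equals $G_1$ for $y\in W$.
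\end{lemma}

\begin{proof}
Let $\Omega^\alpha$ be the part of the domain of $s$ where $s>\min(\alpha,r_m(y)/r(y))$. It lies in $\Omega_m$ for large $\alpha$, and $\Omega^{1/4}\supset\Omega_{m+1}$. Its fibres over $y$ are connected, so extensions are unique. There is therefore a least $\alpha\ge1/4$ such that $F$ extends to $\Omega^\alpha$. Suppose that $\alpha>1/4$. For $y\in W$ we can continue $F$ by $G_1$. So we need only cross the set $\{s=\alpha\le r_m/r,\ y\notin W\}$, which is compact by \eqref{radii}.

At a point of this set put $c_1=c_0\kappa\alpha/4$. Choose $\varphi_1(x)$ and $\varphi_2(y)$ vanishing there, with $d\varphi=ds$, and with both Hessians equal to $c_1(2|\xi^\perp|^2-|\xi^\parallel|^2)$. On planes containing the gradient these Hessians have trace $c_1$. By \eqref{small}, $\hat g_2-\hat g_1=O(r^{7/4})$, and its covariant derivative is $O(tr^{11/4})=o(c_1)$. Thus $\varphi_1$ and $\varphi_2$ are weights for $r^2L_1'$ and $r^2L_2$ on small balls.

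By Lemma~\ref{hess}, $\Hess(s-\varphi)$ is positive definite. So near the point, $\varphi$ is at most a negative multiple of the squared distance to it on $\Sigma=\{s\le\alpha\}$. For small $\gamma$ we can therefore apply Lemma~\ref{hartogs} to $\varphi+2\gamma$, with $\chi$ supported very near the point. This gives a joint solution in a neighbourhood of the point. It agrees with $F$ where $s>\alpha$, by unique continuation: moving $y$ along $\nabla\varphi_2$ increases both $s$ and $\varphi$, and leaves the projection of $\supp\chi$.

Restrict these local extensions to neighbourhoods which are products in the coordinates given by $y$, $s$ and the direction of the geodesic from $y$ to $x$. Every point of an overlap, with another such neighbourhood or with the old domain, is then joined within it to $\{s>\alpha\}$ along a radial geodesic. By unique continuation in $x$ the extensions patch. Compactness now lowers $\alpha$, a contradiction.
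\end{proof}

It remains to prove the estimate in $(A_{m+1})$. Take a function $\chi(y)$ of $\phi$ which is zero for $\phi\le\sigma_{m+1}+1/t$ and one for $\phi\ge\sigma_{m+1}+2/t$, with $\p^\alpha\chi=O(t^{|\alpha|})$. Set
$$v=\chi(y)\bigl(r(x)r(y)\bigr)^{n/2-1}H,\qquad\dot v=r(y)Dv,\qquad\mathcal Dv=\nabla_xv+\nabla_yv .$$
Then $v$ has compact support in $y\in Y_{m+1}$. We measure $\dot v$ in the Euclidean norm. Parallel transport differs from translation by $O(trs)$, so each of $|\dot v|$ and $|\mathcal Dv|$ is bounded by $C$ times the other plus $Ctrs|dv|$.

The power of $r$ in $v$ cancels the first order term created by the conformal change of the Laplacian. The equations $L_1'H=0$ and $L_2H=-\tilde LG_1$ therefore give
\begin{equation}\label{eqs}
\begin{gathered}
|\Delta_xv|\le C(r|\nabla_xv|+t\kappa|v|),\qquad|\Delta_{\hat g_2,y}v|\le C(r|dv|+t\kappa|v|+f),\\
f=r^n\bigl(|\tilde LG_1|+1_S\,(t|\p_yH|+t^2|H|)\bigr).
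\end{gathered}
\end{equation}
Here $\p_yH$ is the coordinate derivative. Let $w=\sqrt s-1$, and define
\begin{gather*}
\mathcal E=\int_{1<s<6}w\bigl(|\mathcal Dv|^2+\kappa|dv|^2+\kappa|v|^2\bigr),\\
\mathcal I(y)^2=\int_{3/2<s<7/2}|v|^2,\qquad\mathcal J(y)^2=\int_{3/2<s<7/2}\bigl(|\dot v|^2+t\kappa|v|^2\bigr).
\end{gather*}
The first integral is over both variables and the other two are over $x$. We have
\begin{equation}\label{norms}
\int\kappa\,\mathcal I^2\le C\mathcal E,\qquad\int\bigl([\chi H]_{m+1}^2+[D(\chi H)]_{m+1}^2\bigr)dy\le C\int\mathcal J^2\le Ct\,\mathcal E .
\end{equation}
By Lemma~\ref{sweep}, the bounds \eqref{decay} hold at stage $m+1$. Applied to $\chi H$, they read
\begin{equation}\label{far}
|v|+s|\nabla_xv|\le Cs^{1-n}\mathcal I,\qquad|\dot v|\le Cs^{1-n}\mathcal J\qquad(s\ge5).
\end{equation}

\begin{lemma}\label{fibre}
For each $y$,
$$\int_{1<s<6}w\bigl(|\nabla_xv|^2+|v|^2\bigr)\le C\int_{1<s<6}w|\nabla_x^\perp v|^2 .$$
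\end{lemma}

\begin{proof}
Let $b(s)$ and $e(s)$ be the integrals of $|\nabla^\perp_xv|^2$ and $|\p_sv|^2-|\nabla_x^\perp v|^2+|v|^2$ over the sphere of radius $s$ about $y$. Rellich's identity, which is the divergence theorem for $2\p_sv\,\nabla_xv-|\nabla_xv|^2\p_s$, together with \eqref{eqs} gives $|e'|\le C(e+2b)$. By Gronwall's inequality and \eqref{far}, $e(s)\le C(\mathcal I^2+\int_s^6b)$. Since $w$ is increasing,
$$\int_1^6w\,(e+2b)\,ds\le C\mathcal I^2+C\int_1^6wb\,ds .$$
It remains to show that $\mathcal I^2\le C\int_1^6wb\,ds$ for large $t$. If not, there is a sequence with $t\to\infty$, $\mathcal I=1$ and $\int_1^6wb\,ds\to0$. In normal coordinates at $y$ the metrics tend to the Euclidean one. By the last inequality and \eqref{far}, the functions $v$ are bounded in $H^1_{\rm loc}(s>1)$. A subsequence converges in $L^2_{\rm loc}$ to a non-zero harmonic function on $\{s>1\}$. This function is radial for $s<6$, hence everywhere, and it is $O(s^{1-n})$. No such function exists.
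\end{proof}

\begin{prop}\label{energy}
$\mathcal E\le t^Ce^{-\sqrt t/2}$.
\end{prop}

\begin{proof}
On the product consider the indefinite forms on covectors
$$A_0=\hat g_1^{-1}\oplus(-\hat g_1^{-1}),\qquad A=\hat g_1^{-1}\oplus\bigl(-|d_ys|_{\hat g_2}^{-2}\,\hat g_2^{-1}\bigr),$$
with $x$ in the first summand. Both vanish on $ds$. Put
$$\Box v=\dv(A\,dv),\qquad Z=A\,ds,\qquad Q=-\tfrac12(\mathcal L_ZA)(dv,dv),$$
and define $Z_0,Q_0$ in the same way from $A_0$. Products of matrix functions are summed over the entries. Since $Zs=0$,
$$\dv\Bigl(w\bigl(Zv\,A\,dv-\tfrac12A(dv,dv)Z\bigr)\Bigr)=w\,Zv\,\Box v+w'|Zv|^2+wQ-\tfrac12w\,(\dv Z)A(dv,dv).$$
Integrate over $\mathcal R=\{1<s<t^4\}$. There is no flux through $s=1$, where $w=0$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{identity}
\int_{\mathcal R}\bigl(\tfrac12w'|Zv|^2+wQ\bigr)\le C\int_{s=t^4}w|Zv|^2+\int_{\mathcal R}\Bigl(\frac{w^2}{2w'}|\Box v|^2+\tfrac12w\,|(\dv Z)A(dv,dv)|\Bigr).
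\end{equation}

We first compare $A$ with $A_0$. Write $O^*$ for bounds which allow a fixed power of $t$. Near a given $y$, use as coordinates $y$ and $z=x-y$, both divided by the value of $r$ there, and normalize $g_1$ at that point. Let $(\eta,\zeta)$ be the dual variables, so that $\eta$ corresponds to $\dot v$. Up to errors whose coefficients are $O^*(r)$ in $C^1$,
$$A_0=2\eta\cdot\zeta-|\eta|^2,\qquad Z_0=\eta\cdot z/|z| .$$
By \eqref{small}, the coefficients of $A-A_0$ and $Z-Z_0$ are $O^*(r^{7/4})$ in $C^1$, and their $y$-derivatives are $O^*(r^{11/4})$.

Up to a constant factor, $Q$ is the Poisson bracket $\{Z,A\}$. Each term of $\{Z_0,A-A_0\}$ and $\{Z-Z_0,A_0\}$ contains either a $y$-derivative, or a $z$- or $\zeta$-derivative of $Z_0$ or $A_0$. The former carries an extra factor $O^*(r)$, and the latter a factor $\eta$ or $O^*(r)$. The bracket of the two differences is $O^*(r^{7/2})$. Also $\dv Z=O^*(r^{7/4})$ by Lemma~\ref{hess}. Consequently
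\begin{align*}
|Q-Q_0|+|(\dv Z)A(dv,dv)|+|Zv-Z_0v|^2&=O^*(r^{7/4})\,(|\dot v|+r|dv|)\,|dv|\\
&=O^*(r^{3/4})\,(|\dot v|^2+r^2|dv|^2).
\end{align*}
We have $r\le e^{-\sqrt t}$ and $|dv|\le C(|\nabla_xv|+|\dot v|)$. By \eqref{norms} and \eqref{far}, the integral of $w$ times this error over $\mathcal R$ is at most $\mathcal E/t$.

Now $|Z_0v|=|(\mathcal Dv)^\parallel|$, and $Q_0$ is the value of $\Hess s$ on $(\nabla_xv,-\nabla_yv)$. By Lemma~\ref{hess}, $Q_0\ge0$ everywhere, and for $1<s<6$
$$|Z_0v|^2+Q_0\ge c\bigl(|\mathcal Dv|^2+\kappa|\nabla^\perp_xv|^2\bigr).$$
In this range $w'\ge cw$. By Lemma~\ref{fibre} and $|\nabla_yv|\le|\mathcal Dv|+|\nabla_xv|$, the left side of \eqref{identity} is at least $(c-C/t)\mathcal E$.

We turn to the right side. By \eqref{far}, $|Zv|\le C(|\dot v|+trs|dv|)\le Cs^{1-n}\mathcal J$ for $s\ge5$. The boundary term is therefore at most
$$Ct^2\,t^{4(1-n)}\int\mathcal J^2\le C\mathcal E/t .$$
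By \eqref{eqs} and the bound on $A-A_0$, we have $|\Box v|\le C(r|dv|+t\kappa|v|+f)$. Also $w^2/w'\le2sw$. Since $r^2=\kappa/t$, the first two terms contribute at most $C\mathcal E/t$ on $\{s<6\}$. On $\{s\ge6\}$, by \eqref{far}, they contribute at most
$$C\int r^2\mathcal I^2\int_6^\infty s^{1/2-n}\,ds+t^C\int r^2\mathcal J^2\le C\mathcal E/t .$$
The quantity $\mathcal E$ is finite, because $F$ is smooth up to $s=1$. For large $t$ we may therefore absorb these terms, and we are left with
$$\mathcal E\le t^C\int_{Y_{m+1}}r^{-n}\sup_{1<s<t^4}f^2\,dy .$$

By \eqref{green} and \eqref{small}, the first term of $f$ is $O(r^{n/2+3/4})$. It contributes at most $t^C\sup r^{3/2}$. On $S$ we have $r_m\ll r$, so \eqref{decay} applies at stage $m$. As $\p_y=D-\p_x$, it bounds the second term of $f$ by $Ct^2r_m^{n/2}([H]_m+[DH]_m)$. By $(A_m)$ this contributes at most $t^C\sup_S(r_m/r)^n$. Now use \eqref{radii}.
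\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Outside $S$ we have $\chi=1$. By \eqref{norms} and Proposition~\ref{energy}, this part of the integral in $(A_{m+1})$ is at most $1/2$. On $S$, \eqref{decay} gives
$$[H]_{m+1}+[DH]_{m+1}\le C(r_m/r)^{n/2}\bigl([H]_m+[DH]_m\bigr),$$
so by \eqref{radii} that part is also at most $1/2$. Thus $(A_m)$ holds for all $m$. Letting $m\to\infty$ in \eqref{small} shows that $\tilde L=0$ on $\{1/2<\phi<2\}$, which is a neighbourhood of $0$. Undoing the dilation and the normalizations gives the theorem.
\end{proof}

\section{Recovery of the manifold}\label{sec:global}

For the Laplacian on forms, the factors $c$ and $J$ of Theorem~\ref{local} are rigid.

\begin{lemma}\label{rigid}
Let $n,k,q_j$ be as in Theorem~\ref{main}. Suppose that on a connected open set
$$\Delta_{g_1}+q_1=c\,J^{-1}(\Delta_{g_2}+q_2)J,$$
and that $c=1$ and $J=I$ on a non-empty open subset. Then $c=1$ and $J=I$ everywhere, $g_1=g_2$, and $q_1=q_2$.
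\end{lemma}

\begin{proof}
The principal symbols give $g_2=cg_1$. Write $c=e^{2f}$, and let $\nabla$ be the connection of $g_1$. Up to terms of order zero, $c\Delta_{g_2}$ is the rough Laplacian, with respect to $g_1$, of the connection
$$\nabla^{g_2}_X+\tfrac{n-2}2\,df(X)=\nabla_X+\bigl(\tfrac n2-1-k\bigr)df(X)+\varrho(X\wedge\nabla f).$$
The first order terms of such an operator determine its connection, so $J$ intertwines $\nabla$ with this one. In terms of $\Theta=e^{(n/2-1-k)f}J$, this says
\begin{equation}\label{parallel}
\nabla_X\Theta=-\varrho(X\wedge\nabla f)\,\Theta .
\end{equation}

Let $0<k<n$, and differentiate \eqref{parallel} in an orthonormal frame $e_a$. Since $\sum_ae_a\wedge\nabla_a\nabla f=0$, the trace gives $|\nabla^*\nabla\Theta|\le C|df|$ locally. The antisymmetric part of $\nabla^2\Theta$ is the commutator of the curvature with $\Theta$, which is $O(|\Theta-I|)$. As $\varrho$ is injective,
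$$|e_a\wedge\nabla_b\nabla f-e_b\wedge\nabla_a\nabla f|\le C(|\Theta-I|+|df|).$$
For $a\ne b$, the $e_a\wedge e_b$ component on the left is $f_{;aa}+f_{;bb}$. Summing gives $|\Delta f|\le C(|\Theta-I|+|df|)$. Unique continuation for the vector $(\Theta-I,f)$ shows that it vanishes, and then $q_1=q_2$.

If $k=0$, applying the hypothesis to the constant $1$ gives $\Delta_{g_2}J=0$, so $J=1$. By \eqref{parallel}, $e^{(n/2-1)f}$ is then constant, and $f=0$ because $n\ge3$. If $k=n$, the Hodge star reduces the hypothesis to the case $k=0$. So $f=0$, and \eqref{parallel} gives $J=I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the extended manifolds of Lemma~\ref{cap}, and fix a ball $U_0\Subset U$. A \emph{match} is a local isometry $\Phi$ from an open subset of the interior of $\tilde M_1$ into the interior of $\tilde M_2$ such that $\Phi^*q_2=q_1$ and
$$\Phi^*G_2f=G_1f\quad\text{for all }f\in C_c^\infty(U_0).$$
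The identity on $U$ is a match. A match satisfies $|G_1f(y)|=|G_2f(\Phi y)|$, so by Lemma~\ref{points} matches are injective and agree on overlaps. Let $\Phi$ be the union of all matches, and let $W_0$ be the component of its domain containing $U_0$. For $y\in W_0$, the difference of the kernels $G_1$ and $\Phi^*G_2$ solves the transposed homogeneous equation in $x\in W_0$, and it vanishes on $U_0$. Hence $G_1=\Phi^*G_2$ on $W_0\times W_0$.

Suppose that $W_0$ is not the whole interior. Then it contains a small geodesic ball whose boundary meets $\p W_0$ at an interior point $p$. This point is outside the domain of $\Phi$, and in particular outside $U$. Along the radius to $p$, the map $\Phi$ converges to a point $p_2\in\tilde M_2$ with $|G_1f(p)|=|G_2f(p_2)|$ for all $f$. By Lemmas~\ref{cap} and~\ref{points}, $p_2$ lies neither on $\p\tilde M_2$, where $G_2f=0$, nor in $U$.

Shrink the ball, keeping it tangent at $p$, and call it $W$. The exponential maps at its centre and at the image of its centre extend $\Phi|_W$ to a diffeomorphism near $p$. Pull back the second operator and its kernel by this diffeomorphism, and apply Theorem~\ref{local}. The difference between pulling back a form and pulling back its components can be included in $J$. Lemma~\ref{rigid} then gives a local isometry $\Phi'$ near $p$ which equals $\Phi$ on $W$ and satisfies $\Phi'^*q_2=q_1$. The form $\Phi'^*G_2f-G_1f$ solves the homogeneous equation near $p$ and vanishes on $W$. So it vanishes near $p$, and $\Phi'$ is a match. This contradicts the choice of $p$.

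Thus $\Phi$ is defined on the whole interior. Exchanging the manifolds gives a map in the opposite direction, which is its inverse by Lemma~\ref{points}. Since $\Phi$ is the identity on $U$, it restricts to an isometry between the interiors of $M_1$ and $M_2$. This isometry preserves the distance to the boundary and the normal geodesics. It therefore extends smoothly to the boundary, where it is the identity on $\{\psi>0\}$.

Finally, two isometries of a connected manifold which agree on an open piece of the boundary are equal. Repeating the construction with cap functions whose positivity sets contain $\{\psi>0\}$ and any given point of $\Gamma$ shows that $\Phi$ fixes all of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{natural}]
The Hodge star identifies the natural maps in degrees $0$ and $n$, so we may assume $k<n$. Let $*_\p$, $d_\p$ and $\delta_\p$ be the operators of the boundary metric $h$. On the boundary,
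$$\iota^*{*u}=\pm*_\p\beta,\qquad\iota^*{*du}=\pm*_\p(\p_n\alpha-d_\p\beta),\qquad\iota^*\delta u=\delta_\p\alpha-\p_n\beta+\mathcal S\beta,$$
where the endomorphism $\mathcal S$ is determined by $h$ and $\p_nh$.

As in~\cite{jl}, the diagonal blocks of $\Pi$ have principal symbols $\pm|\xi|*_\p$, acting on $k$-forms and, if $k>0$, on $(n-k)$-forms. Their equality gives first $h_2=ch_1$ on $\Gamma$. It then gives $c^{(n-2)/2-k}=1$ and, if $k>0$, also $c^{k-(n+2)/2}=1$. In every admitted case one of these exponents is non-zero, so $h_1=h_2$ on $\Gamma$.

If $k=0$, the maps $\Lambda^\Gamma$ now agree. If $0<k<n$, they differ by a multiplication operator, coming from $\mathcal S$, whose symbol is even in $\xi$. The odd part of \eqref{symbol} with $l=1$ still vanishes, so $\p_nh_1=\p_nh_2$ on $\Gamma$. The multiplication operator is therefore zero, and Theorem~\ref{main} applies.
\end{proof}

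\end{document}
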